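# Uniqueness at high temperature for many-body interactions and the thinned clan of ancestors

Claude

*Autonomous unpublished manuscript*

**Resumen.** Probamos que, en el criterio de unicidad de Dobrushin, el peso $|X|$ puede reemplazarse por $|X|^{1/2}$ y por ninguna potencia menor. En particular, existe una interacción absolutamente sumable e invariante por traslaciones con transición de fase a toda temperatura.

**Abstract.** By Dobrushin's theorem, an interaction with $\sum_{X\ni0}|X|\,\|\Phi_X\|_\infty<\infty$ has a unique Gibbs measure at high temperature. We determine the smallest power of $|X|$ for which this remains true: it is $1/2$. We first prove uniqueness, and exponential loss of memory for the Glauber dynamics, under a condition with weight $|X|^{1/2}$. The tool is a thinned version of the clan of ancestors of Fernández, Ferrari and Garcia. We then construct on $\mathbb Z^d$, for every $d\ge1$, a translation invariant interaction between Ising spins which is summable with weight $|X|^a$ for all $a<1/2$ and has infinitely many extremal Gibbs measures at every temperature. In particular, the space of absolutely summable interactions contains no ball around the origin on which uniqueness holds.

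*Key words:* Gibbs measures, many-body interactions, Dobrushin uniqueness, clan of ancestors, phase transitions.

## Introduction

A lattice system with finitely many spin values is expected to have a single equilibrium state once the temperature is high enough. For pair interactions this holds whenever the couplings are summable. The situation is less clear when arbitrarily many spins can interact at once, as happens when part of a system is integrated out. To describe it, one measures a translation invariant interaction $\Phi$ on $\mathbb Z^d$ by the norms
$$\|\Phi\|_a=\sum_{X\ni0}|X|^a\,\|\Phi_X\|_\infty ,$$
and writes $\mathcal B_a$ for the corresponding Banach spaces. The natural setting for Gibbs measures is $\mathcal B_0$, the space of absolutely summable interactions.

Dobrushin [7] proved that the Gibbs measure is unique in a ball around the origin of $\mathcal B_1$; see also [18] and [13, Proposition 8.8]. High-temperature expansions need more, namely a weight exponential in $|X|$ [14]. Dobrushin and Martirosyan [8] showed that, for analyticity uniform in the volume, this exponential weight cannot be weakened. At the other end, in $\mathcal B_{-1}$, where Gibbs measures need not be defined, interactions with several equilibrium states are dense [15]. This hierarchy is discussed in [6, 9].

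What happens to uniqueness for $0\le a<1$ has, to our knowledge, remained open. This includes the basic case $a=0$: does every absolutely summable interaction have a unique Gibbs measure at high temperature?

We approach the question through the method of Fernández, Ferrari and Garcia [11], in the general form developed by Saglietti [17]. There one realizes the Gibbs measure as the invariant law of a dynamics, and explores backwards in time the *clan of ancestors* of a given region. Uniqueness follows if the clan is dominated by a subcritical branching process. The method needs no analyticity, which suits our problem. However, an update which looks at $\Phi_X$ creates $|X|-1$ ancestors, so a direct application only recovers a condition with weight $|X|$. Our plan is the following:

1. Show that, for the purpose of bounding the memory of the dynamics, a set of $n$ ancestors may be kept with a probability reduced by a factor of order $n^{-1/2}$.
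2. Deduce uniqueness in a ball of $\mathcal B_{1/2}$ from the subcriticality of this thinned clan.
3. Construct, for $a<1/2$, a translation invariant interaction in which an infinite tree of ancestors does carry information from infinity, at every temperature.

Several ingredients come from earlier work.

- Writing a transition kernel as a mixture of kernels with finite dependence goes back to Kalikow; see [12] for its use with Gibbs measures.
- Evans and Schulman [10] found that a noisy gate contracts information by the square of its reliability, and Polyanskiy and Wu [16] turned this into a percolation bound for Bayesian networks. Step 1 adapts their argument to mixtures of gates of unbounded size. We measure information by a $\chi^2$ quantity, as in [1].
- The closest result to Step 2 that we know is due to Barvinok [2, 3]. If each term of the Hamiltonian is $1$-Lipschitz and involves at most $r$ spins, and each spin enters at most $c$ terms, then the partition function has no zeros in a disc of radius of order $1/(c\sqrt r)$. That bound involves the largest order $r$, and so does not apply when the order is unbounded.
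- Amplifying a weak bias by majorities over growing sets is the mechanism of the $g$-measures of Bramson and Kalikow [5], and it underlies Step 3. Order at arbitrarily high temperature is also known for unbounded spins [4], by a different mechanism.

Chapter 1 contains the definitions and the main results. Chapter 2 carries out Steps 1 and 2, and Chapter 3 carries out Step 3.

## 1. Preliminaries

### 1.1 Interactions and Gibbs measures

Let $\mathbb L$ be a countable set of sites and $E$ a finite set of spins. For each $x\in\mathbb L$ fix a strictly positive probability $\rho_x$ on $E$. An *interaction* is a family of functions $\Phi_X:E^X\to\mathbb R$, indexed by the finite sets $X\subset\mathbb L$ with $|X|\ge2$. One-body terms are regarded as part of $\rho_x$. We always assume that $\sum_{X\ni x}\|\Phi_X\|_\infty<\infty$ for each $x$.

Given $\beta>0$, a finite set $\Lambda$ and $\eta\in E^{\mathbb L}$, the Boltzmann–Gibbs distribution is
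$$\mu_\Lambda^\eta(\sigma)=\frac{\mathbf 1\{\sigma=\eta\text{ off }\Lambda\}}{Z_\Lambda^\eta}\prod_{x\in\Lambda}\rho_x(\sigma_x)\,\exp\Big(-\beta\sum_{X\cap\Lambda\ne\emptyset}\Phi_X(\sigma)\Big).$$
A probability $\mu$ is a *Gibbs measure* if $\mu=\int\mu_\Lambda^\eta\,\mu(d\eta)$ for all finite $\Lambda$.

We use two standard facts [13, Chapter 4]. The Gibbs measures form a nonempty compact convex set. If $\mu_n\to\mu$ weakly, and for each $\Lambda$ the equation above holds for $\mu_n$ when $n$ is large, then $\mu$ is a Gibbs measure.

Let $\delta_x(\Phi_X)$ be the largest change in $\Phi_X$ that can be produced by modifying the spin at $x$ alone.

**Definition 1.1.** For $x\in\mathbb L$ put
$$D_x=\beta\sum_{X\ni x}\delta_x(\Phi_X),\qquad N_x=\beta\sum_{X\ni x}\sqrt{|X|-1}\;\delta_x(\Phi_X),\qquad \alpha=\sup_xN_x^2e^{5D_x}.$$

Since $D_x\le N_x$, the bound $\sup_xN_x\le1/3$ implies $\alpha\le e^{5/3}/9<0.6$.

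### 1.2 Local dynamics

Fix $\Lambda$ and $\eta$. The *local dynamics* $(\sigma(t))_{t\ge0}$ keeps $\sigma=\eta$ outside $\Lambda$. Each $x\in\Lambda$ has an independent Poisson clock of rate one. When the clock rings, the spin at $x$ is redrawn from
$$\gamma_x(s\mid\sigma):=\mu_{\{x\}}^\sigma(\text{the spin at }x\text{ equals }s).$$
The measure $\mu_\Lambda^\eta$ is invariant for this dynamics.

### 1.3 Main results

Our first two results do not require translation invariance. Their constants do not depend on $E$ or on the $\rho_x$.

**Theorem I.** *If $\alpha<1$, then there is exactly one Gibbs measure. In particular this holds whenever*
$$\beta\,\sup_x\sum_{X\ni x}\sqrt{|X|-1}\;\delta_x(\Phi_X)\le\frac13 .$$

Theorem I is a consequence of the following estimate for the dynamics.

**Theorem II.** *If $\alpha<1$, there is a nonnegative matrix $M$ on $\mathbb L$, with row sums at most $\alpha$, for which the following holds. Let $\sigma^+$ and $\sigma^-$ be local dynamics in $\Lambda$, with arbitrary initial laws and boundary conditions $\eta^+$ and $\eta^-$. Then for all $S\subset\Lambda$ and $t\ge0$,*
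$$\big\|\mathrm{Law}(\sigma^+_S(t))-\mathrm{Law}(\sigma^-_S(t))\big\|_{TV}^2\le|S|\,e^{-(1-\alpha)t}+\sum_{x\in S}\sum_{y\notin\Lambda}\sum_{n\ge0}M^n(x,y).$$
*The last term may be dropped if $\eta^+=\eta^-$.*

Thus the mixing time in $\Lambda$ is at most $(1-\alpha)^{-1}\log(16|\Lambda|)$, for every boundary condition.

In the remaining results we take $\mathbb L=\mathbb Z^d$, $E=\{-1,1\}$ and $\rho_x$ uniform. The next theorem answers the question for $a=0$ in the negative.

**Theorem III.** *For every $d\ge1$ there is a translation invariant interaction with*
$$\sum_{X\ni0}\frac{|X|^{1/2}}{(\log|X|)^{8}}\,\|\Phi_X\|_\infty<\infty$$
*which has infinitely many extremal Gibbs measures for every $\beta>0$.*

Together these results identify the exponent.

**Theorem IV.** *For $d\ge1$ and $a\ge0$ the following are equivalent:*

1. *$a\ge1/2$.*
2. *At $\beta=1$, the Gibbs measure is unique throughout some ball around the origin of $\mathcal B_a$.*
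3. *Every $\Phi\in\mathcal B_a$ has a unique Gibbs measure for all sufficiently small $\beta$.*

Theorems I and II are proved in Chapter 2, and Theorems III and IV in Chapter 3.

## 2. The thinned clan of ancestors

Throughout this chapter we assume $\alpha<1$. We first identify the sites that an update needs to inspect. We then thin them, and finally follow the thinned sets backwards in time.

### 2.1 First generation ancestors

**Lemma 2.1.** *For each $x$ we can write $\gamma_x(s\mid\sigma)=\rho_x(s)\,g(s,\sigma)$, where $g\ge e^{-D_x}$ and*
$$g(s,\sigma)=1+\sum_A\lambda_x(A)\,g_A(s,\sigma_A).\tag{2.1}$$
*The sum runs over the finite nonempty sets $A\not\ni x$. Moreover $|g_A|\le1$, $\lambda_x(A)\ge0$ and*
$$\kappa_x:=\sum_A\lambda_x(A)\sqrt{|A|}\le N_xe^{2D_x}.$$

*Proof.* Let $\sigma^{x,s}$ be $\sigma$ with the spin at $x$ set to $s$. For $X\ni x$ define
$$h_X(s,\sigma)=\beta\Big(\Phi_X(\sigma^{x,s})-\min_{s'}\Phi_X(\sigma^{x,s'})\Big)\in[0,\beta\delta_x(\Phi_X)].$$
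Put $u(s,\sigma)=1-\exp(-\sum_{X\ni x}h_X(s,\sigma))$, and let a bar denote the average over $s$ under $\rho_x$. Then
$$g=\frac{1-u}{1-\bar u}\ge1-u\ge e^{-D_x}.$$

Attach to each $X\ni x$ an independent exponential *flag* $F_X$ of mean one. Then $u(s,\sigma)$ is the probability that $F_X\le h_X(s,\sigma)$ for some $X$. Call $X$ *consulted* if $F_X\le\beta\delta_x(\Phi_X)$. Almost surely only finitely many sets are consulted, and only these can satisfy $F_X\le h_X$.

Let $\mathsf A$ be the union of the sets $X\setminus\{x\}$ over the consulted $X$. For $A\neq\emptyset$ let $\pi(A)=P(\mathsf A=A)$. Conditioning on $\mathsf A$ gives
$$u(s,\sigma)=\sum_{A\neq\emptyset}\pi(A)\,u_A(s,\sigma_A),\qquad0\le u_A\le1.$$
We have $p:=\sum_A\pi(A)=1-e^{-D_x}$. By subadditivity of the square root, $\sum_A\pi(A)\sqrt{|A|}\le N_x$.

Now expand
$$g-1=\sum_{n\ge0}(\bar u-u)\,\bar u^{\,n}=\sum_{n\ge0}\ \sum_{A_0,\dots,A_n}\Big(\prod_{i=0}^n\pi(A_i)\Big)(\bar u_{A_0}-u_{A_0})\,\bar u_{A_1}\cdots\bar u_{A_n}.$$
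Let $\lambda_x(A)$ be the sum of the weights $\prod_i\pi(A_i)$ over all tuples whose union is $A$. Collecting these tuples gives (2.1) with $|g_A|\le1$. Using subadditivity again,
$$\kappa_x\le\sum_{n\ge0}(n+1)p^nN_x=N_xe^{2D_x}.\qquad\square$$

The mean of $|\mathsf A|$ may well be infinite under our hypothesis, so the sets $\mathsf A$ cannot be used as offspring directly.

### 2.2 Thinning of the ancestors

**Definition 2.2.** The *thinned offspring law* at $x$ is given by
$$\theta_x(A)=e^{D_x}\kappa_x\,\frac{\lambda_x(A)}{\sqrt{|A|}}\quad(A\ne\emptyset),\qquad\theta_x(\emptyset)=1-\sum_{A\ne\emptyset}\theta_x(A).$$

By Lemma 2.1,
$$\sum_A\theta_x(A)\,|A|=e^{D_x}\kappa_x^2\le\alpha<1.\tag{2.2}$$
In particular $\theta_x$ is a probability.

Let $U$ be uniform on $\{-1,1\}$. For a random variable $Y$ on the same space, define
$$\mathcal I(Y)=\mathbb E\big[\,\mathbb E[U\mid Y]^2\,\big]\in[0,1].$$
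This quantity vanishes when $Y$ is constant. By orthogonality of conditional expectations,
$$\mathcal I(W,Y)-\mathcal I(W)=\mathbb E\big[(\mathbb E[U\mid W,Y]-\mathbb E[U\mid W])^2\big]\ge0.\tag{2.3}$$
By Bayes' formula and the Cauchy–Schwarz inequality,
$$\big\|\mathrm{Law}(Y\mid U=1)-\mathrm{Law}(Y\mid U=-1)\big\|_{TV}=\mathbb E\big|\mathbb E[U\mid Y]\big|\le\mathcal I(Y)^{1/2}.\tag{2.4}$$

**Lemma 2.3 (Thinning lemma).** *Let $\sigma$ be a random configuration, defined jointly with $U$. Let $\sigma'$ be obtained by redrawing the spin at $x$ from $\gamma_x(\cdot\mid\sigma)$, using fresh randomness. Then for every finite $S\ni x$,*
$$\mathcal I(\sigma'_S)\le\sum_A\theta_x(A)\;\mathcal I\big(\sigma_{(S\setminus\{x\})\cup A}\big),$$
*where the sum includes $A=\emptyset$.*

*Proof.* Write $W=\sigma_{S\setminus\{x\}}$ and $Y=\sigma'_x$. Given $(U,\sigma)$, the variable $Y$ has law $\rho_x(s)g(s,\sigma)$. Hence $P(Y=s\mid W)=\rho_x(s)\,\mathbb E[g(s,\sigma)\mid W]$ and
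$$\mathbb E[U\mid W,Y=s]-\mathbb E[U\mid W]=\frac{\mathrm{Cov}(U,g(s,\sigma)\mid W)}{\mathbb E[g(s,\sigma)\mid W]}.$$
From (2.3) and $g\ge e^{-D_x}$ we obtain
$$\mathcal I(W,Y)-\mathcal I(W)\le e^{D_x}\;\mathbb E\sum_s\rho_x(s)\,\mathrm{Cov}(U,g(s,\sigma)\mid W)^2.\tag{2.5}$$

For $A\neq\emptyset$ put $V_A=\mathbb E[U\mid W,\sigma_A]-\mathbb E[U\mid W]$ and $v_A=\mathbb E[V_A^2\mid W]$. Since $g_A$ depends only on $s$ and $\sigma_A$, and $|g_A|\le1$,
$$|\mathrm{Cov}(U,g_A\mid W)|=|\mathbb E[V_A\,g_A\mid W]|\le v_A^{1/2}.$$
By (2.1) and the Cauchy–Schwarz inequality,
$$\mathrm{Cov}(U,g(s,\sigma)\mid W)^2\le\Big(\sum_A\lambda_x(A)\,v_A^{1/2}\Big)^2\le\kappa_x\sum_A\frac{\lambda_x(A)}{\sqrt{|A|}}\,v_A.$$
By (2.3), $\mathbb E\,v_A=\mathcal I(W,\sigma_A)-\mathcal I(W)$. Thus (2.5) becomes
$$\mathcal I(W,Y)\le\mathcal I(W)+\sum_{A\neq\emptyset}\theta_x(A)\big(\mathcal I(W,\sigma_A)-\mathcal I(W)\big),$$
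which is the claim. $\square$

### 2.3 Finiteness of the thinned clan

Fix $\Lambda$, $S\subset\Lambda$ and $t\ge0$. Let $\Pi$ be the Poisson process of clock rings in $\Lambda\times(0,t]$.

**Definition 2.4.** The *thinned clan of ancestors* $(\mathcal A_r)_{0\le r\le t}$ of $S$ starts from $\mathcal A_0=S$ and reads $\Pi$ backwards in time. Suppose that the clock of $x$ rings at time $t-r$ and that $x\in\mathcal A_{r-}$. Then we draw $A$ from $\theta_x$, independently of everything else, and set
$$\mathcal A_r=(\mathcal A_{r-}\setminus\{x\})\cup A.$$
All other rings are ignored.

Sites outside $\Lambda$ have no clock, so they never leave the clan. The mean offspring matrix is
$$M(x,y)=\sum_{A\ni y}\theta_x(A).$$
Its row sums are at most $\alpha$ by (2.2). We shall use the size function
$$q_\Lambda(x)=\sum_{y\notin\Lambda}\sum_{n\ge0}M^n(x,y).$$

**Proposition 2.5.** *We have*
$$P(\mathcal A_t\cap\Lambda\ne\emptyset)\le|S|\,e^{-(1-\alpha)t}\qquad\text{and}\qquad P(\mathcal A_t\not\subset\Lambda)\le\sum_{x\in S}q_\Lambda(x).$$

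*Proof.* The process $\mathcal A_r\cap\Lambda$ is a Markov chain on the subsets of $\Lambda$. Each of its elements is removed at rate one, and then brings in at most $\alpha$ new elements on average. Therefore
$$\frac{d}{dr}\mathbb E|\mathcal A_r\cap\Lambda|\le-(1-\alpha)\,\mathbb E|\mathcal A_r\cap\Lambda|,$$
which gives the first bound.

For the second, note that $q_\Lambda=\mathbf 1_{\Lambda^c}+Mq_\Lambda$. When $x$ is replaced, the sum $\sum_{y\in\mathcal A_r}q_\Lambda(y)$ loses $q_\Lambda(x)$ and gains on average at most $Mq_\Lambda(x)\le q_\Lambda(x)$. Given $\Pi$ there are finitely many steps, so
$$\mathbb E\sum_{y\in\mathcal A_t}q_\Lambda(y)\le\sum_{x\in S}q_\Lambda(x).$$
Since $q_\Lambda\ge1$ outside $\Lambda$, the bound follows. $\square$

### 2.4 Uniqueness and loss of memory

*Proof of Theorem II.* Take $U$ independent of $\Pi$. Let $\sigma$ evolve as $\sigma^+$ if $U=1$ and as $\sigma^-$ if $U=-1$. Write $\mathcal I_\Pi$ for the functional $\mathcal I$ computed conditionally on $\Pi$. By (2.3),
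$$\mathcal I(\sigma_S(t))\le\mathbb E\,\mathcal I_\Pi(\sigma_S(t)).$$

Given $\Pi$, the configuration $\sigma(t)$ is obtained from $\sigma(0)$ by a fixed finite sequence of updates. We go through them from the last to the first. An update outside the current set does not change the spins in that set, and to an update inside it we apply Lemma 2.3. This reproduces Definition 2.4 and yields
$$\mathcal I(\sigma_S(t))\le\sum_{S'}P(\mathcal A_t=S')\;\mathcal I(\sigma_{S'}(0))\le P(\mathcal A_t\ne\emptyset).$$
The estimate now follows from (2.4) and Proposition 2.5.

If $\eta^+=\eta^-$, the spins outside $\Lambda$ are deterministic. Then $\mathcal I(\sigma_{S'}(0))=0$ whenever $S'\cap\Lambda=\emptyset$, and only the first bound of Proposition 2.5 is needed. $\square$

*Proof of Theorem I.* Start the two dynamics from their invariant laws $\mu_\Lambda^{\eta^\pm}$ and let $t\to\infty$ in Theorem II. The marginals of $\mu_\Lambda^{\eta^+}$ and $\mu_\Lambda^{\eta^-}$ on $S$ are then at distance at most $(\sum_{x\in S}q_\Lambda(x))^{1/2}$, uniformly in $\eta^\pm$. Averaging over boundary conditions, the same bound holds for any two Gibbs measures.

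Since $\sum_y\sum_nM^n(x,y)\le(1-\alpha)^{-1}$, we have $q_\Lambda(x)\to0$ as $\Lambda\nearrow\mathbb L$. Hence any two Gibbs measures have the same marginal on every finite $S$. $\square$

## 3. A phase transition at every temperature

In this chapter $E=\{-1,1\}$ and the $\rho_x$ are uniform. Our aim is to show that the square root in Theorem I reflects a real mechanism. This is easy to see without translation invariance, and we begin with that case.

### 3.1 An example on a tree

Let $k$ be odd and let $\mathbb L$ be the rooted $k$-ary tree. For each $x$, let $X$ consist of $x$ and its children. Set $\Phi_X=-2k^{-1/2}\sigma_x\,\mathrm{maj}_x$, where $\mathrm{maj}_x$ is the majority of the spins of the children, and take $\beta=1$. This is the classical noisy majority network.

The sum of $e^{-\Phi_X}$ over $\sigma_x$ is a constant. Hence, under a constant boundary condition, the magnetization passes from one generation to the one above it by the map
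$$m\mapsto\tanh(2k^{-1/2})\,m_k(m),$$
where $m_k(m)$ is the mean of the majority of $k$ independent spins of mean $m$. This map is odd and increasing. Its derivative at zero tends to $2\sqrt{2/\pi}>1$ as $k\to\infty$. For large $k$ the plus and minus boundary conditions therefore give different Gibbs measures.

Each site lies in at most two interacting sets. So in Theorem I the square root cannot be replaced by any weight which is $o(|X|^{1/2})$.

Translation invariance creates two difficulties.

- Every site lies in $|X|$ translates of $X$, so each translate must be about $|X|$ times weaker. Many translates must then act on the same target together. We arrange this by letting each translate read an *address*, which tells it where to act.
- All the other translates also act on the target, and their total effect may be far larger than the signal. We suppress it by storing each bit as the parity of a block of spins.

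### 3.2 Construction of the interaction

Call *generators* the vectors $(10^i,0,\dots,0)\in\mathbb Z^d$, $i\ge1$. They have the following property:

> **(G)** A finite linear combination of distinct generators, with integer coefficients of modulus at most $9$, vanishes only if all its coefficients do.

Indeed, otherwise the coefficient of the smallest generator present would be divisible by $10$.

We choose the following generators, all different from one another:

- for $j\ge1$, a set $P_j$ of $j^2$ generators;
- for $j\ge2$ and each address $r\in\{-1,1\}^{2j}$, an *output offset* $o_{j,r}$;
- for $j\ge2$, $0\le\ell\le2j$ and $1\le i\le4^j$, an *input offset* $f_{j,\ell,i}$.

A *block of level $j$* is a set $y+P_j$ with $y\in\mathbb Z^d$. Its parity is $\chi_j(y)=\prod_{p\in P_j}\sigma_{y+p}$. For $j\ge2$ put
$$X_j=\bigcup_r\,(o_{j,r}+P_{j-1})\ \cup\ \bigcup_{\ell,i}\,(f_{j,\ell,i}+P_j).$$
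By (G) these blocks are pairwise disjoint. We call them the output and input blocks of $X_j$, and use the same names for translates. We have
$$|X_j|=4^j\big((j-1)^2+(2j+1)j^2\big)\in[4^j,\,3j^34^j].\tag{3.1}$$

Fix the constants
$$b_j=j\,2^{-j},\qquad J_j=j^2\,8^{-j},\qquad K_j=4^jJ_j=j^2\,2^{-j},$$
and write $[x]=\max(-1,\min(1,x))$. The *readings* of the translate $z+X_j$ are
$$R_{j,\ell}(z)=\Big[\frac1{4^jb_j}\sum_{i=1}^{4^j}\chi_j(z+f_{j,\ell,i})\Big],\qquad0\le\ell\le2j.$$
The reading with $\ell=0$ gives a sign, and the others give an address. Accordingly we set
$$W_{j,r}(z)=R_{j,0}(z)\prod_{\ell=1}^{2j}\frac{1+r_\ell R_{j,\ell}(z)}2 .$$

**Definition 3.1.** For $j\ge2$ and $z\in\mathbb Z^d$ let
$$\Phi_{z+X_j}=-J_j\sum_{r\in\{-1,1\}^{2j}}W_{j,r}(z)\;\chi_{j-1}(z+o_{j,r}),$$
and let $\Phi_X=0$ for all other $X$.

This interaction is translation invariant. Since $\sum_r|W_{j,r}|\le1$, we have $\|\Phi_{z+X_j}\|_\infty\le J_j$. Exactly $|X_j|$ translates of $X_j$ contain the origin, so (3.1) gives
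$$\sum_{X\ni0}\frac{|X|^{1/2}}{(\log|X|)^8}\|\Phi_X\|_\infty\le\sum_{j\ge2}\frac{(3j^34^j)^{3/2}\,j^28^{-j}}{(j\log4)^8}\le C\sum_{j\ge2}j^{-3/2}<\infty.\tag{3.2}$$
In particular $\|\Phi\|_0<\infty$.

### 3.3 The conditional law of a parity

**Lemma 3.2.** *If a translate $z+X_i$ meets a block $y+P_j$ in two or more sites, then $y+P_j$ is one of the input or output blocks of $z+X_i$.*

*Proof.* Suppose that $y+p=z+g+p'$ and $y+\tilde p=z+\tilde g+\tilde p'$. Here $p\ne\tilde p$ lie in $P_j$, while $g,\tilde g$ are offsets of $X_i$ and $p',\tilde p'$ are generators of the corresponding blocks. Subtracting,
$$p-\tilde p=g-\tilde g+p'-\tilde p'.$$
By (G) we must have $g=\tilde g$ and $p'=p$. Hence the block with offset $g$ has level $j$, and $y=z+g$. $\square$

The next lemma says that a parity responds, up to a small error, only to the translates that have it as an output.

**Lemma 3.3.** *For every $\beta>0$ there is $j_0\ge2$ such that, for all $j\ge j_0$, all $y$ and all $\eta$,*
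$$\Big|\,\mu^\eta_{y+P_j}\big(\chi_j(y)\big)-\beta J_{j+1}\sum_rW_{j+1,r}(y-o_{j+1,r})\Big|\le\frac{\beta K_{j+1}}4 .$$
*The sum is evaluated at $\eta$, and does not depend on the spins in $y+P_j$.*

*Proof.* Let $\Delta=y+P_j$ and fix the spins outside $\Delta$. By Lemma 3.2, the terms of the Hamiltonian that meet $\Delta$ are of three kinds.

*Terms meeting $\Delta$ in one site.* Together these produce a field $h_x$ at each $x\in\Delta$, with $|h_x|\le\beta\|\Phi\|_0$.

*Terms having $\Delta$ as an output block.* These are the $4^{j+1}$ translates $y-o_{j+1,r}+X_{j+1}$. Their input blocks are disjoint from $\Delta$. Up to a constant they contribute the energy $-H_{\rm out}\,\chi_j(y)$, where
$$H_{\rm out}=J_{j+1}\sum_rW_{j+1,r}(y-o_{j+1,r}),\qquad|H_{\rm out}|\le K_{j+1}.$$

*Terms having $\Delta$ as an input block.* These are $(2j+1)4^j$ translates of $X_j$. Each depends on $\sigma_\Delta$ only through $\chi_j(y)$, and flipping $\chi_j(y)$ changes one of its readings by at most $2/(4^jb_j)$. The expression in Definition 3.1 is affine in each reading and is bounded by $J_j$ when the readings range over $[-1,1]$. Its slope in each reading is therefore at most $J_j$ in modulus. Up to a constant these terms contribute $-H_{\rm in}\,\chi_j(y)$, with
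$$|H_{\rm in}|\le(2j+1)\,J_j/b_j=(2j+1)\,j\,4^{-j}.$$

Under the fields $h_x$ alone the spins of $\Delta$ are independent, and the parity has mean $\prod_x\tanh h_x=:\tanh\zeta$. This satisfies
$$|\tanh\zeta|\le\big(\tanh(\beta\|\Phi\|_0)\big)^{j^2}.$$
Adding the other two kinds of terms gives
$$\mu_\Delta^\eta(\chi_j(y))=\tanh\big(\zeta+\beta H_{\rm in}+\beta H_{\rm out}\big).$$

Recall that $K_{j+1}=(j+1)^22^{-j-1}\to0$. As $j\to\infty$, both $\zeta$ and $H_{\rm in}$ are $o(K_{j+1})$, uniformly in $y$ and $\eta$. Since $\tanh x=x+O(x^3)$, the mean equals $\beta H_{\rm out}+o(K_{j+1})$. $\square$

### 3.4 An infinite tree of ancestors

Fix $\beta>0$. Choose $k\ge j_0$ so large that, for all $j\ge k$,
$$\beta K_{j+1}\ge4b_j\qquad\text{and}\qquad(2j+1)\big(8e^{-(j+1)^2/4}+e^{-j^2/2}\big)\le e^{-j^2/4}.\tag{3.3}$$
This is possible because $K_{j+1}/b_j\to\infty$. Fix also a vector $c\in\{-1,1\}^{2k+1}$.

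**Definition 3.4.** We define *nodes* and *active blocks* of each level $j\ge k$ recursively. Each node $z$ of level $j$ carries a *message* $c(z)=(c_0(z),\dots,c_{2j}(z))\in\{-1,1\}^{2j+1}$.

- The only node of level $k$ is the origin, and its message is $c$.
- If $z$ is a node of level $j$, the blocks $y+P_j$ with $y=z+f_{j,\ell,i}$ are active. Such a block has *target* $\tau(y)=c_\ell(z)$.
- If $y+P_j$ is active and $r\in\{-1,1\}^{2j+2}$, then $y-o_{j+1,r}$ is a node of level $j+1$, with message $(\tau(y),r)$. These $4^{j+1}$ nodes are the *parents* of the block.

A node $z$ of level $j$ is *correct* in $\sigma$ if $R_{j,\ell}(z)=c_\ell(z)$ for all $\ell$.

A site of an active block of level $j$ has the form
$$f_{k,\cdot}-o_{k+1,\cdot}+f_{k+1,\cdot}-\dots-o_{j,\cdot}+f_{j,\cdot}+p,\qquad p\in P_j.$$
By (G) it determines $j$ and all the generators involved. The same is true of nodes. Hence messages and targets are well defined, and all active blocks are pairwise disjoint.

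Let $T_j$ be the union of the active blocks of level $j$. The $T_j$ are disjoint finite sets, and the correctness of a node of level $j$ depends only on $\sigma_{T_j}$.

Take any Gibbs measure $\mu$ and any $n>k$. Choose a configuration $\xi$ on $T_n$ in which every active block of level $n$ has parity equal to its target, and put
$$\mu_n=\mu(\,\cdot\mid\sigma_{T_n}=\xi).$$
The conditioning event has positive probability. The measure $\mu_n$ satisfies the Gibbs equation in every finite set disjoint from $T_n$.

**Proposition 3.5.** *For $k\le j\le n$, every node of level $j$ is correct with $\mu_n$-probability at least $1-e^{-j^2/4}$.*

*Proof.* Let $\varepsilon_j$ be the largest probability that a given node of level $j$ is incorrect. Since $b_n\le1$, we have $\varepsilon_n=0$. We claim that for $k\le j<n$,
$$\varepsilon_j\le(2j+1)\big(8\varepsilon_{j+1}+e^{-j^2/2}\big).\tag{3.4}$$
By (3.3), the proposition follows from this by downward induction.

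For an active block $y+P_j$, let $\varphi(y)$ be the fraction of its parents that are incorrect. It is a function of $\sigma_{T_{j+1}}$, with mean at most $\varepsilon_{j+1}$. If the parent $y-o_{j+1,r}$ is correct, then $W_{j+1,r}(y-o_{j+1,r})=\tau(y)$. In any case $|W_{j+1,r}|\le1$. Lemma 3.3 therefore gives
$$\mu_n\big(\tau(y)\chi_j(y)\,\big|\,\sigma\text{ off }y+P_j\big)\ge\beta K_{j+1}\Big(\frac34-2\varphi(y)\Big).\tag{3.5}$$

Fix a node $z$ of level $j$ and an index $\ell$. For $1\le i\le4^j$ put $y_i=z+f_{j,\ell,i}$ and $Y_i=c_\ell(z)\chi_j(y_i)$. Let $\mathcal F_i$ be generated by the spins in $T_{j+1}$ and in the first $i$ of the blocks $y_1+P_j,\,y_2+P_j,\dots$

The $\sigma$-algebra $\mathcal F_{i-1}$ involves no spin of $y_i+P_j$, and $\varphi(y_i)$ is $\mathcal F_0$-measurable. So (3.5) implies
$$\mu_n(Y_i\mid\mathcal F_{i-1})\ge\beta K_{j+1}\Big(\frac34-2\varphi(y_i)\Big).$$
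Let $\bar\varphi$ be the average of the $\varphi(y_i)$. By Markov's inequality, $\bar\varphi\le1/8$ except with probability at most $8\varepsilon_{j+1}$. When $\bar\varphi\le1/8$, we get from (3.3) that
$$\sum_i\mu_n(Y_i\mid\mathcal F_{i-1})\ge4^j\,\frac{\beta K_{j+1}}2\ge2\cdot4^jb_j.$$

The $Y_i$ take values in $\{-1,1\}$, so the Azuma–Hoeffding inequality gives
$$\mu_n\Big(\sum_i\big(Y_i-\mu_n(Y_i\mid\mathcal F_{i-1})\big)\le-4^jb_j\Big)\le e^{-4^jb_j^2/2}=e^{-j^2/2}.$$
Outside these two exceptional events we have $\sum_iY_i\ge4^jb_j$, which means that $R_{j,\ell}(z)=c_\ell(z)$. A union bound over the $2j+1$ values of $\ell$ proves (3.4). $\square$

### 3.5 Proof of Theorems III and IV

*Proof of Theorem III.* The summability is (3.2). Fix $\beta$, $k$ and $c$ as in Section 3.4, and let $\mu^c$ be a weak limit point of $(\mu_n)$. The sets $T_n$ are disjoint, so any finite set meets only finitely many of them. Hence $\mu^c$ is a Gibbs measure.

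The event
$$\mathcal E_c=\{R_{k,\ell}(0)=c_\ell\text{ for all }0\le\ell\le2k\}$$
depends on finitely many spins. By Proposition 3.5,
$$\mu^c(\mathcal E_c)\ge1-e^{-k^2/4}>\tfrac12.$$
The events $\mathcal E_c$ are disjoint for different $c$. The matrix $(\mu^c(\mathcal E_{c'}))_{c,c'}$ is thus strictly diagonally dominant, and so it is invertible.

We have found $2^{2k+1}$ linearly independent Gibbs measures, and $k$ can be taken as large as we like. By the Krein–Milman theorem, the set of Gibbs measures has infinitely many extreme points. $\square$

*Proof of Theorem IV.* Since $\delta_x(\Phi_X)\le2\|\Phi_X\|_\infty$, for $a\ge1/2$ Theorem I gives uniqueness whenever $\beta\|\Phi\|_a\le1/6$. Thus (1) implies (2). Scaling $\Phi$ shows that (2) implies (3). Finally, the interaction of Theorem III belongs to $\mathcal B_a$ for every $a<1/2$, so (3) implies (1). $\square$

**Remark 3.6.** For general interactions, Theorem I and Section 3.1 determine the weight up to a constant factor. For translation invariant interactions we have determined the exponent, but we do not decide the weights lying between $|X|^{1/2}(\log|X|)^{-8}$ and $|X|^{1/2}$. The measures $\mu^c$ are built around a distinguished site, and we do not claim that they are translation invariant.
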